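\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition*}{Definition}

\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\newcommand*\diff{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\BMW}{\mathsf{BMW}}

\title{A nonlinear Maurey--Pisier theorem for type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Maurey--Pisier theorem for arbitrary metric spaces. For $p\in[1,2)$, a metric space fails to have Enflo type greater than $p$ if and only if it contains almost isometric copies of all the cubes $(\{-1,1\}^k,\f(\rho/k))$, where $\rho$ is the Hamming metric and $\f$ is a fixed function with $\f(1)=1$ and $\f(t)\leq t^{1/p}$. The same condition characterizes the failure of Bourgain--Milman--Wolfson type greater than $p$ and the failure of metric stable type $p$. In particular, every metric space which does not contain the Hamming cubes has nontrivial Enflo type. We use this theorem to solve a problem of Bourgain, Milman and Wolfson (1986). If the supremal type of $\MM$ is $p\in(1,2)$, then $(\{-1,1\}^k,\|\cdot\|_p)$ embeds into $\MM$ with distortion $k^{o(1)}$, and with distortion bounded by the type $p$ constant when the supremum is attained. Both estimates are optimal, so the distortion can be unbounded. We also determine the obstructions to Enflo type at all exponents $p\geq2$.
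\end{abstract}

\maketitle

\section{Introduction}

We equip $\{-1,1\}^n$ with the Hamming metric $\rho(x,y)=\#\{i:\ x(i)\neq y(i)\}$, so that $\|x-y\|_p=2\rho(x,y)^{1/p}$. For $S\subseteq\{1,\ldots,n\}$, let $x^S$ be the point obtained from $x$ by changing the signs of the coordinates in $S$. Given a metric space $(\MM,d_\MM)$ and a function $f:\{-1,1\}^n\to\MM$, we write
\begin{equation}
\dd_if(x)\eqdef d_\MM\big(f(x),f(x^{\{i\}})\big) \qquad\mbox{and}\qquad \nabla f(x)\eqdef\big(\dd_1f(x),\ldots,\dd_nf(x)\big).
\end{equation}
Under an expectation, $x$ is always uniformly distributed on $\{-1,1\}^n$. Nonlinear type inequalities bound the diagonals $d_\MM(f(x),f(-x))$ in terms of $\nabla f$. In this paper we identify the finite configurations that a metric space must contain when these inequalities fail.

\subsection{Type and cubes in metric spaces}

The distortion $\cc_\MM(\mathsf{N})$ of a metric space $(\mathsf{N},d_{\mathsf N})$ in $\MM$ is the infimum of those $D\geq1$ for which there exist $\lambda>0$ and $g:\mathsf{N}\to\MM$ with
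\begin{equation} \label{eq:distortion}
\forall\ u,v\in\mathsf{N},\qquad \lambda d_{\mathsf N}(u,v)\leq d_\MM\big(g(u),g(v)\big)\leq D\lambda d_{\mathsf N}(u,v).
\end{equation}
Maurey and Pisier \cite{MP76} proved that an infinite-dimensional Banach space of supremal Rademacher type $p$ contains almost isometric copies of $\ell_p^k$ for every $k$. Metric versions of such results are among the objectives of the Ribe program (see \cite{Nao12}). We shall consider three notions of type for metric spaces, each of which requires an inequality to hold for every $n\in\N$ and every $f:\{-1,1\}^n\to\MM$. The space $\MM$ has \emph{Enflo type} $p\in[1,\infty)$ with constant $T$ if
\begin{equation} \label{eq:enflo}
\E\, d_\MM\big(f(x),f(-x)\big)^p\leq T^p\,\E\|\nabla f(x)\|_p^p,
\end{equation}
see \cite{Enf69,Enf78}. Following Bourgain, Milman and Wolfson \cite{BMW86}, it has \emph{BMW type} $p\in[1,2]$ if
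\begin{equation} \label{eq:bmw}
\E\, d_\MM\big(f(x),f(-x)\big)^2\leq T^2n^{\frac2p-1}\,\E\|\nabla f(x)\|_2^2.
\end{equation}
We denote the least $T$ in \eqref{eq:bmw} by $\BMW_p(\MM)$ and set $p_\MM\eqdef\sup\{p\in[1,2]:\ \BMW_p(\MM)<\infty\}$. Finally, following Eskenazis \cite{Esk23}, it has \emph{metric stable type} $p\in[1,2)$ with constant $T$ if
\begin{equation} \label{eq:stable}
\E\, d_\MM\big(f(x),f(-x)\big)^p\leq T^p\,\E\|\nabla f(x)\|_{p,\infty}^p.
\end{equation}
Here $\|a\|_{p,\infty}=\max_i i^{1/p}a_i^\ast$, where $a^\ast$ is the nonincreasing rearrangement of $(|a_i|)_{i=1}^n$. (Our normalization of $\dd_if$ differs from that of \cite{Esk23} by a factor of $2$.)

For normed spaces these notions are well understood. The number $p_\MM$ is the supremal Rademacher type by \cite{BMW86}, and it is also the supremal Enflo type by a theorem of Pisier \cite{Pis86}. Ivanisvili, van Handel and Volberg \cite{IVV20} showed that Enflo type $p$ is equivalent to Rademacher type $p$, and the equivalence of \eqref{eq:stable} with stable type $p$ is proven in \cite{Esk23}. For general metric spaces, the main structural result is the theorem of \cite{BMW86} that $p_\MM=1$ implies $\cc_\MM(\{-1,1\}^k,\rho)=1$ for all $k$. The search for an analogue when $p_\MM\in(1,2)$ began in \cite{BMW86}, and it was recorded as an open problem in \cite{Nao14} and \cite{Esk23}. Our main result provides this analogue. The obstructions turn out to be the following transforms of the Hamming metric.

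\begin{definition*}
Let $p\in[1,\infty)$. A $p$-profile is a function $\f:[0,1]\to[0,1]$ with $\f(0)=0$, $\f(1)=1$ and
\begin{equation} \label{eq:profile}
\forall\ s,t\in[0,1],\qquad |\f(s)-\f(t)|\leq|s-t|^{1/p}.
\end{equation}
Let $\HH_k^\f$ be the set $\{-1,1\}^k$ with the distance $\f(\rho(u,v)/k)$. A metric space $\MM$ contains $\f$-cubes if $\cc_\MM(\HH_k^\f)=1$ for every $k\in\N$.
\end{definition*}

Applying \eqref{eq:profile} with $s=0$ and $s=1$, we see that every $p$-profile satisfies
\begin{equation} \label{eq:profile-bounds}
\forall\ t\in[0,1],\qquad \frac tp\leq 1-(1-t)^{1/p}\leq\f(t)\leq t^{1/p}.
\end{equation}
Definition \eqref{eq:distortion} makes sense for $\HH_k^\f$ without assuming the triangle inequality, which is automatic when $\cc_\MM(\HH_k^\f)=1$. The model example is $\f(t)=t^{1/p}$, for which $\HH_k^\f$ is a rescaling of the $\ell_p$-cube $(\{-1,1\}^k,\|\cdot\|_p)$.

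\begin{theorem} \label{thm:main}
For every metric space $\MM$ and every $p\in[1,2)$, the following are equivalent.
\begin{enumerate}
\item[(i)] $p<p_\MM$.
\item[(ii)] $\MM$ has Enflo type $r$ for some $r>p$.
\item[(iii)] $\MM$ has metric stable type $p$.
\item[(iv)] There is no $p$-profile $\f$ for which $\MM$ contains $\f$-cubes.
\end{enumerate}
\end{theorem}

Thus the three notions of type have the same critical exponent in $[1,2]$, and metric stable type is an open condition on $p$ in every metric space. By \eqref{eq:profile-bounds}, the only $1$-profile is $\f(t)=t$. The case $p=1$ therefore strengthens the theorem of \cite{BMW86} from BMW type to Enflo type.

\begin{corollary} \label{cor:enflo}
For every metric space $\MM$, exactly one of the following holds: $\MM$ has Enflo type $r$ for some $r>1$, or $\cc_\MM(\{-1,1\}^k,\rho)=1$ for every $k\in\N$.
\end{corollary}

To the best of our knowledge, nontrivial Enflo type had been deduced from the absence of Hamming cubes only for special classes, such as normed spaces \cite{Pis86} and lamplighter spaces \cite{GRR26}.

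Pisier \cite{Pis83} gave a finitary form of the Maurey--Pisier theorem, in which the dimension of the copy of $\ell_p^k$ is controlled by the stable type $p$ constant. It was asked in \cite{Esk23} whether metric stable type yields a nonlinear counterpart. The next theorem shows that it does.

\begin{theorem} \label{thm:quant}
Fix $p\in[1,2)$, $k\in\N$ and $\e\in(0,1]$. If a metric space $\MM$ does not have metric stable type $p$ with constant $\frac{500k^24^k}{(2-p)\e^2}$, then $\cc_\MM(\HH_k^\f)\leq1+\e$ for some $p$-profile $\f$.
\end{theorem}

\subsubsection*{About the proof}

Suppose that $f$ is extremal for an inequality such as \eqref{eq:enflo} whose best constant is large. Let $S$ be a random set of coordinates of density $t$ and consider $Z_t=d_\MM(f(x),f(x^S))$. Comparing $f$ with its restrictions to subcubes shows that $\E Z_t/\E Z_1$ is a $p$-profile. Moreover, $Z_t$ is a \emph{real-valued} function of independent variables, whose gradient is controlled by $\nabla f$. Since $p\leq2$, a scalar Poincar\'e inequality shows that the fluctuations of $Z_t$ are much smaller than $\E Z_1$. Hence, if the coordinates are grouped at random into $k$ blocks, all distances in the resulting $k$-dimensional cube are close to their expectations.

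Extracting symmetric configurations by concentration of measure is a classical method of the linear theory, see for instance Amir and Milman \cite{AM80}. In the metric setting, Naor \cite{Nao14} obtained cubes by passing to $\ell_2$-products of $\MM$, as we recall below. Here concentration takes the place of the product. A different use of the concentration of pairwise distances appears in the extrapolation theorem of Altschuler, Dodos, Tikhomirov and Tyros \cite{ADTT25} for expanders.

\subsection{The problem of Bourgain, Milman and Wolfson}

In its original form, the Maurey--Pisier problem for BMW type asks whether
\begin{equation} \label{eq:problem}
p_\MM\in(1,2)\quad\Longrightarrow\quad\sup_{k\in\N}\cc_\MM\big(\{-1,1\}^k,\|\cdot\|_{p_\MM}\big)<\infty.
\end{equation}
The real line shows that $p_\MM=2$ must be excluded. The implication \eqref{eq:problem} was proven under an additional geometric hypothesis in \cite[Section~4]{BMW86}. Naor \cite[Theorem~1.15]{Nao14} showed that if the supremum defining $p=p_\MM$ is attained, then each $\ell_p$-cube embeds with distortion at most $\BMW_p(\MM)^2$ into the product $\ell_2^N(\MM)$ for some $N$. Theorem \ref{thm:main} gives embeddings into $\MM$ itself.

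\begin{theorem} \label{thm:bmw}
Let $\MM$ be a metric space with $p=p_\MM\in(1,2)$. Then $\cc_\MM(\{-1,1\}^k,\|\cdot\|_p)=k^{o(1)}$ as $k\to\infty$. Moreover,
\begin{equation} \label{eq:attained}
\forall\ k\in\N,\qquad \cc_\MM\big(\{-1,1\}^k,\|\cdot\|_p\big)\leq\BMW_p(\MM).
\end{equation}
\end{theorem}

In particular, \eqref{eq:problem} is true when the supremum is attained. It is false in general, and neither estimate of Theorem \ref{thm:bmw} can be improved.

\begin{theorem} \label{thm:examples}
Fix $p\in(1,2)$.
\begin{enumerate}
\item[(a)] For every sequence $\kappa_k\geq1$ with $\kappa_k=k^{o(1)}$, there is a metric space $\MM$ with $p_\MM=p$ such that
\begin{equation}
\forall\ q\in[1,\infty),\qquad \sup_{k\in\N}\frac{\cc_\MM(\{-1,1\}^k,\|\cdot\|_q)}{\kappa_k}=\infty.
\end{equation}
\item[(b)] For every integer $\Lambda\geq2$, there is a metric space $\MM$ with $p_\MM=p$ such that
\begin{equation}
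\sup_{k\in\N}\cc_\MM\big(\{-1,1\}^k,\|\cdot\|_p\big)=\BMW_p(\MM)=\Lambda^{1/p}.
\end{equation}
\end{enumerate}
\end{theorem}

The spaces in (a) do not contain the $\ell_q$-cubes uniformly for any $q<\infty$. Consequently, the profiles in Theorem \ref{thm:main} cannot be replaced by power functions.

\subsubsection*{Products}

Naor \cite{Nao14} also asked whether, for $q\in(1,2)$, uniform embeddability of the $\ell_q$-cubes into the products $\ell_2^N(\MM)$ implies their uniform embeddability into $\MM$. Theorem \ref{thm:examples}(a), applied with $p<q$, and the following proposition give a negative answer for every such $q$.

\begin{proposition} \label{prop:products}
If $p_\MM<2$ and $q\in(p_\MM,\infty)$, then $\inf_{N\in\N}\cc_{\ell_2^N(\MM)}(\{-1,1\}^k,\|\cdot\|_q)=1$ for all $k\in\N$.
\end{proposition}

\subsection{Enflo type beyond 2}

A metric space, such as a snowflake of the line, can have Enflo type greater than $2$. In this range there is exactly one more obstruction. We say that $\MM$ \emph{contains $\alpha$-H\"older paths} if for every $k\in\N$ and $\e>0$ there are $a_0,\ldots,a_k\in\MM$ with $a_0\neq a_k$ and
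\begin{equation} \label{eq:path}
\forall\ i,j\in\{0,\ldots,k\},\qquad d_\MM(a_i,a_j)\leq(1+\e)\Big(\frac{|i-j|}{k}\Big)^\alpha d_\MM(a_0,a_k).
\end{equation}

\begin{theorem} \label{thm:large}
Fix $p\in[2,\infty)$. A metric space has Enflo type $r$ for some $r>p$ if and only if it contains neither $\frac2p$-H\"older paths nor $\f$-cubes for any $p$-profile $\f$.
\end{theorem}

Both obstructions are needed, as $(\R,|\cdot|^{2/p})$ contains only the first and $(\ell_1,\|\cdot\|_1^{1/p})$ only the second. For $p<2$ the triangle inequality rules out $\frac2p$-H\"older paths, so by Theorem \ref{thm:main} the same statement holds for every $p\in[1,\infty)$.


\section{Preliminaries} \label{sec:prel}

\subsection{Probability}

Our only analytic tool is a Poincar\'e inequality for real-valued functions.

\subsubsection*{Product spaces}

Inequalities of the following kind go back to Talagrand \cite{Tal93} and to Bobkov and G\"otze \cite{BG99}. We include a short proof, which adapts the heat flow argument of \cite{IVV20} (see \cite{Esk23} for the biased cube).

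\begin{lemma} \label{lem:poincare}
Let $\omega=(\omega_1,\ldots,\omega_n)$ have independent coordinates, each taking finitely many values, and let $\omega'$ be an independent copy of $\omega$. For a real-valued function $W$, set $\Delta_i=W(\omega)-W(\omega^{(i)})$, where $\omega^{(i)}$ is obtained from $\omega$ by replacing $\omega_i$ with $\omega_i'$. Then,
\begin{equation}
\forall\ q\in[1,2],\qquad \big\|W(\omega)-\E W(\omega)\big\|_{L_q}\leq\frac\pi2\bigg\|\Big(\sum_{i=1}^n\Delta_i^2\Big)^{1/2}\bigg\|_{L_q}.
\end{equation}
\end{lemma}

\begin{proof}
Fix a function $h$ with $\|h(\omega)\|_{L_{q'}}\leq1$, where $q'$ is the conjugate exponent. For $u\in[0,1]$, let $\xi_1,\ldots,\xi_n\in\{0,1\}$ be independent Bernoulli variables of mean $u$, independent of $(\omega,\omega')$. Define $\omega^\xi$ by taking $\omega_i'$ where $\xi_i=1$ and $\omega_i$ where $\xi_i=0$, and note that $\omega^\xi$ has the law of $\omega$. The polynomial $G(u)=\E[W(\omega)h(\omega^\xi)]$ satisfies $G(0)-G(1)=\E[(W(\omega)-\E W(\omega))h(\omega)]$. Differentiating the law of $\xi$, we get for $u\in(0,1)$ that
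\begin{equation} \label{eq:derivative}
G'(u)=\sum_{i=1}^n\E\big[\eta_iW(\omega)h(\omega^\xi)\big],\qquad\mbox{where }\ \eta_i=\frac{\xi_i-u}{u(1-u)}.
\end{equation}
Let $h_i^b$ be the value of $h(\omega^\xi)$ when $\xi_i$ is set to $b$. Averaging over $\xi_i$ shows that the $i$-th term in \eqref{eq:derivative} is $\E[W(\omega)(h_i^1-h_i^0)]$. Exchanging $\omega_i$ and $\omega_i'$ preserves the joint law, exchanges $h_i^0$ and $h_i^1$, and turns $W(\omega)$ into $W(\omega^{(i)})$. Hence this term equals
\begin{equation*}
\tfrac12\E\big[\Delta_i(h_i^1-h_i^0)\big]=\tfrac12\E\big[\eta_i\Delta_ih(\omega^\xi)\big].
\end{equation*}
Given $(\omega,\omega')$, the $\eta_i$ are independent and centered, with variance $\frac{1}{u(1-u)}$. By H\"older's inequality and the assumption $q\leq2$,
\begin{equation*}
|G'(u)|\leq\frac12\Big\|\sum_{i=1}^n\eta_i\Delta_i\Big\|_{L_q}\leq\frac{1}{2\sqrt{u(1-u)}}\bigg\|\Big(\sum_{i=1}^n\Delta_i^2\Big)^{1/2}\bigg\|_{L_q}.
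\end{equation*}
It remains to integrate over $u\in(0,1)$ and to take the supremum over $h$.
\end{proof}

\subsubsection*{Concentration of distances}

Let $U_1,\ldots,U_n$ be independent uniform variables on $(0,1)$, independent of $x$, and let $S_t=\{i:\ U_i\leq t\}$ for $t\in[0,1]$. For every $t$, the point $x^{S_t}$ is uniform and independent of $(U_1,\ldots,U_n)$. Given $f:\{-1,1\}^n\to\MM$, we define
\begin{equation}
Z_t^f\eqdef d_\MM\big(f(x),f(x^{S_t})\big),
\end{equation}
so that $Z_0^f=0$ and $Z_1^f=d_\MM(f(x),f(-x))$.

\begin{lemma} \label{lem:conc}
Suppose that $F:\MM\times\MM\to\R$ satisfies $|F(a,b)-F(a',b')|\leq d_\MM(a,a')+d_\MM(b,b')$ for all $a,a',b,b'\in\MM$. For every $f:\{-1,1\}^n\to\MM$, $t\in[0,1]$ and $q\in[1,2]$, the random variable $W=F(f(x),f(x^{S_t}))$ satisfies
\begin{equation} \label{eq:conc}
\|W-\E W\|_{L_q}\leq\pi\big(\E\|\nabla f(x)\|_2^q\big)^{1/q}.
\end{equation}
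In particular, this holds for $W=Z_t^f$.
\end{lemma}

\begin{proof}
The pairs $\omega_i=(x(i),x^{S_t}(i))$ are independent and determine $W$. Resampling $\omega_i$ affects only the $i$-th coordinates of $x$ and $x^{S_t}$, so $|\Delta_i|\leq\dd_if(x)+\dd_if(x^{S_t})$. Since both points are uniform, \eqref{eq:conc} follows from Lemma \ref{lem:poincare}.
\end{proof}

\subsection{Profiles}

We shall need two elementary facts. The first produces test functions for type inequalities, and the second shows that the absence of $\f$-cubes is witnessed in a fixed dimension.

\begin{lemma} \label{lem:test}
Suppose that $\MM$ contains $\f$-cubes, and let $t_1,\ldots,t_n$ be positive rational numbers with $t_1+\cdots+t_n\leq1$. For every $\e>0$ there exist $\lambda>0$ and $f:\{-1,1\}^n\to\MM$ such that for all $x$ and $i$,
\begin{equation}
\dd_if(x)\leq(1+\e)\lambda\f(t_i)\qquad\mbox{and}\qquad d_\MM\big(f(x),f(-x)\big)\geq\lambda\f(t_1+\cdots+t_n).
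\end{equation}
\end{lemma}

\begin{proof}
Let $N$ be a common denominator of $t_1,\ldots,t_n$. Map $\{-1,1\}^n$ to $\{-1,1\}^N$ by repeating the $i$-th coordinate $t_iN$ times and setting the remaining coordinates equal to $1$. Then compose with an embedding of $\HH_N^\f$ of distortion at most $1+\e$.
\end{proof}

Taking all the $t_i$ equal and letting $\e\to0$, we see that if $\MM$ contains $\f$-cubes and has Enflo type $r$ or BMW type $r$ with constant $T$, then
\begin{equation} \label{eq:test}
\f(nt)\leq Tn^{1/r}\f(t)\qquad\mbox{for every } n\in\N \mbox{ and every rational } t\in(0,\tfrac1n].
\end{equation}

\begin{lemma} \label{lem:compact}
Let $1\leq p<r_0<\infty$ and suppose that there is no $p$-profile $\f$ for which $\MM$ contains $\f$-cubes. Then there exist $r\in(p,r_0]$, $k\in\N$ and $\e\in(0,1]$ such that $\cc_\MM(\HH_k^\f)>1+\e$ for every $r$-profile $\f$.
\end{lemma}

\begin{proof}
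Otherwise, setting $r_j=p+(r_0-p)/j$, we can find $r_j$-profiles $\f_j$ with $\cc_\MM(\HH_{j!}^{\f_j})\leq1+\frac1j$. All of them are $r_0$-profiles, so by the Arzel\`a--Ascoli theorem a subsequence converges uniformly. The limit $\f$ is a $p$-profile. Fix $k\in\N$. For $j\geq k$, repeating each coordinate $j!/k$ times embeds $\HH_k^{\f_j}$ isometrically into $\HH_{j!}^{\f_j}$. By \eqref{eq:profile-bounds}, $\f_j(i/k)/\f(i/k)\to1$ along the subsequence for each $i\in\{1,\ldots,k\}$. Hence $\cc_\MM(\HH_k^\f)=1$ for every $k$, which is a contradiction.
\end{proof}


\section{Proof of Theorems \ref{thm:main} and \ref{thm:quant}} \label{sec:main}

The central step is the following dichotomy. We state it under a general concentration hypothesis, so that it can also be used in Section \ref{sec:large}.

\begin{proposition} \label{prop:extract}
Fix $1\leq q\leq r<\infty$ and $A>0$, and write $\mathcal{N}(f)=(\E\|\nabla f(x)\|_r^q)^{1/q}$. Let $\MM$ be a metric space such that, for every $n\in\N$ and every $f:\{-1,1\}^n\to\MM$,
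\begin{equation} \label{eq:hyp}
\forall\ t\in[0,1],\qquad \big\|Z_t^f-\E Z_t^f\big\|_{L_q}\leq A\,\mathcal{N}(f).
\end{equation}
Let $k\in\N$ and $\e\in(0,1]$. Then either $\cc_\MM(\HH_k^\f)\leq1+\e$ for some $r$-profile $\f$, or for every $n\in\N$, every function $f:\{-1,1\}^n\to\MM$ satisfies
\begin{equation} \label{eq:extract}
\big\|Z_1^f\big\|_{L_q}\leq\frac{2Ark4^k}{\e}\,\mathcal{N}(f).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $f_0:\{-1,1\}^n\to\MM$ violates \eqref{eq:extract}, and let $\MM_0$ be its image. Among the finitely many nonconstant functions $f:\{-1,1\}^n\to\MM_0$, choose one which maximizes $\E Z_1^f/\mathcal{N}(f)$, and call the maximum $K$. Applying \eqref{eq:hyp} to $f_0$ with $t=1$, we get
\begin{equation} \label{eq:Klarge}
K\geq\frac{\E Z_1^{f_0}}{\mathcal{N}(f_0)}\geq\frac{2Ark4^k}{\e}-A\geq\frac{3Ark4^k}{2\e}.
\end{equation}
Set $m(t)=\E Z_t^f$ and $\f(t)=m(t)/m(1)$, and note that $m(1)=K\mathcal{N}(f)$.

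We first show that $\f$ is an $r$-profile. For $S\subseteq\{1,\ldots,n\}$ and $y\in\{-1,1\}^n$, define $f_{S,y}:\{-1,1\}^n\to\MM_0$ by $f_{S,y}(x)=f(z)$, where $z$ agrees with $x$ on $S$ and with $y$ outside $S$. Then
\begin{equation*}
f_{S,y}(-x)=f(z^S)\qquad\mbox{and}\qquad\dd_if_{S,y}(x)={\bf 1}_{\{i\in S\}}\dd_if(z).
\end{equation*}
The maximality of $K$ gives
\begin{equation} \label{eq:restrict}
\E_x\,d_\MM\big(f(z),f(z^S)\big)\leq K\bigg(\E_x\Big(\sum_{i\in S}\dd_if(z)^r\Big)^{q/r}\bigg)^{1/q},
\end{equation}
an inequality which is trivial if $f_{S,y}$ is constant. Now let $S=S_t$ and let $y$ be uniform and independent of $(x,S_t)$. Then $z$ is uniform and independent of $S_t$. Averaging \eqref{eq:restrict} and using the concavity of $u\mapsto u^{1/q}$ and $u\mapsto u^{q/r}$, we obtain
\begin{equation} \label{eq:mt}
m(t)\leq K\bigg(\E_z\Big(\E_{S_t}\sum_{i\in S_t}\dd_if(z)^r\Big)^{q/r}\bigg)^{1/q}=Kt^{1/r}\mathcal{N}(f)=t^{1/r}m(1).
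\end{equation}
For $s<t$, the pair $(x^{S_s},x^{S_t})$ has the same law as $(x,x^{S_{t-s}})$. The triangle inequality thus gives $|m(t)-m(s)|\leq m(t-s)$, and \eqref{eq:mt} shows that $\f$ is an $r$-profile.

Next we construct the embedding. Let $c(1),\ldots,c(n)$ be independent uniform elements of $\{1,\ldots,k\}$, independent of $x$, and consider the random function
\begin{equation}
\forall\ u\in\{-1,1\}^k,\qquad g(u)\eqdef f\big(x(1)u(c(1)),\ldots,x(n)u(c(n))\big).
\end{equation}
Fix $u\neq v$. The argument of $f$ in $g(u)$ is uniform and independent of $c$. The argument in $g(v)$ is obtained from it by flipping the set $\{i:\ u(c(i))\neq v(c(i))\}$, which has the law of $S_{\rho(u,v)/k}$. Therefore $d_\MM(g(u),g(v))$ has the law of $Z^f_{\rho(u,v)/k}$. There are fewer than $4^k/2$ unordered pairs $\{u,v\}$, so \eqref{eq:hyp} and \eqref{eq:Klarge} give
\begin{equation}
\E\max_{u\neq v}\Big|d_\MM\big(g(u),g(v)\big)-m\big(\rho(u,v)/k\big)\Big|\leq\frac{4^kA}{2}\,\mathcal{N}(f)=\frac{4^kA}{2K}\,m(1)\leq\frac{\e}{3}\cdot\frac{m(1)}{rk}.
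\end{equation}
By \eqref{eq:profile-bounds}, $m(\rho(u,v)/k)\geq m(1)/(rk)$ whenever $u\neq v$. Some realization of $g$ therefore satisfies
\begin{equation*}
\forall\ u\neq v,\qquad 1-\frac\e3\leq\frac{d_\MM(g(u),g(v))}{m(1)\f(\rho(u,v)/k)}\leq1+\frac\e3.
\end{equation*}
As $(1+\frac\e3)/(1-\frac\e3)\leq1+\e$, we conclude that $\cc_\MM(\HH_k^\f)\leq1+\e$.
\end{proof}

If $r\leq2$, then $\|\cdot\|_2\leq\|\cdot\|_r$, and Lemma \ref{lem:conc} shows that \emph{every} metric space satisfies \eqref{eq:hyp} with $A=\pi$. Since $2\pi r\leq13$, we have proven the following.

\begin{theorem} \label{thm:dichotomy}
Fix $1\leq q\leq r\leq2$, $k\in\N$ and $\e\in(0,1]$. If a metric space $\MM$ satisfies $\cc_\MM(\HH_k^\f)>1+\e$ for every $r$-profile $\f$, then for any $n\in\N$, every function $f:\{-1,1\}^n\to\MM$ satisfies
\begin{equation} \label{eq:dichotomy}
\Big(\E\,d_\MM\big(f(x),f(-x)\big)^q\Big)^{1/q}\leq\frac{13k4^k}{\e}\big(\E\|\nabla f(x)\|_r^q\big)^{1/q}.
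\end{equation}
\end{theorem}

To pass to metric stable type, we shall use that for $1\leq p<r\leq2$ and $a\in\R^n$,
\begin{equation} \label{eq:weak}
\|a\|_r\leq\Big(\sum_{i=1}^\infty i^{-r/p}\Big)^{1/r}\|a\|_{p,\infty}\leq\Big(\frac{r}{r-p}\Big)^{1/r}\|a\|_{p,\infty}\leq\frac{2}{r-p}\|a\|_{p,\infty}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that (iv) fails, so that $\MM$ contains $\f$-cubes for a $p$-profile $\f$. If $\MM$ has Enflo type $r$ or BMW type $r$, then \eqref{eq:test} with $t=\frac1n$ gives $1\leq Tn^{1/r-1/p}$ for all $n$, whence $r\leq p$. Thus (i) and (ii) fail. For (iii), let $h_n=\sum_{i=1}^n\frac1i$ and apply Lemma \ref{lem:test} with $t_i=\frac{1}{ih_n}$ and $\e=1$. The resulting function has diagonals of length at least $\lambda$, while $\dd_if\leq2\lambda(ih_n)^{-1/p}$ and hence $\|\nabla f(x)\|_{p,\infty}\leq2\lambda h_n^{-1/p}$ for all $x$. Since $h_n\to\infty$, (iii) fails as well.

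Now assume (iv). By Lemma \ref{lem:compact} and Theorem \ref{thm:dichotomy}, there are $r\in(p,2]$ and $C<\infty$ such that
\begin{equation} \label{eq:mixed}
\forall\ q\in[1,r],\qquad\big\|Z_1^f\big\|_{L_q}\leq C\big(\E\|\nabla f(x)\|_r^q\big)^{1/q}
\end{equation}
for all $n$ and all $f:\{-1,1\}^n\to\MM$. The case $q=r$ gives (ii). The case $q=p$ and \eqref{eq:weak} give (iii). Finally, the case $q=1$, Lemma \ref{lem:conc} and H\"older's inequality yield
\begin{equation*}
\big\|Z_1^f\big\|_{L_2}\leq\E Z_1^f+\big\|Z_1^f-\E Z_1^f\big\|_{L_2}\leq\big(Cn^{\frac1r-\frac12}+\pi\big)\big(\E\|\nabla f(x)\|_2^2\big)^{1/2}.
\end{equation*}
Therefore $\BMW_r(\MM)\leq C+\pi$, which proves (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
Let $r=p+\frac{(2-p)\e}{9k}\in(p,2]$. We claim that $\cc_\MM(\HH_k^\psi)\leq1+\frac\e2$ for some $r$-profile $\psi$. Otherwise, Theorem \ref{thm:dichotomy} with $q=p$ and \eqref{eq:weak} would give metric stable type $p$ with constant
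\begin{equation*}
\frac{26k4^k}{\e}\cdot\frac{2}{r-p}=\frac{468k^24^k}{(2-p)\e^2},
\end{equation*}
contrary to the assumption. It remains to approximate $\psi$ by a $p$-profile. For $u\in(0,1]$, we have
\begin{equation} \label{eq:gamma}
u^{1/r}-u^{1/p}\leq\Big(\frac1p-\frac1r\Big)u^{1/r}\log\frac1u\leq\frac{r-p}{ep}\leq\gamma\eqdef\frac{\e}{18k}.
\end{equation}
Consider the functions
\begin{equation*}
\f_1(t)=\inf_{s\in[0,1]}\big\{\psi(s)+|s-t|^{1/p}\big\}\qquad\mbox{and}\qquad\f_2(t)=1-(1-t)^{1/p}.
\end{equation*}
Both satisfy \eqref{eq:profile}, vanish at $0$ and take values in $[0,1]$, and $\f_2(1)=1$. Hence $\f=\max\{\f_1,\f_2\}$ is a $p$-profile. Since $\psi$ is an $r$-profile, \eqref{eq:gamma} gives $\psi-\gamma\leq\f_1\leq\psi$ and $\f_2\leq\psi+\gamma$, so $|\f-\psi|\leq\gamma$. As $\psi\geq\frac{1}{2k}$ on $[\frac1k,1]$, we have $|\f/\psi-1|\leq\frac\e9$ on this interval. Consequently,
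\begin{equation*}
\cc_\MM(\HH_k^\f)\leq\Big(1+\frac\e2\Big)\frac{1+\e/9}{1-\e/9}\leq\Big(1+\frac\e2\Big)\Big(1+\frac\e4\Big)\leq1+\e.\qedhere
\end{equation*}
\end{proof}


\section{Proof of Theorem \ref{thm:bmw}} \label{sec:bmw}

A $p$-profile is bounded above by $t^{1/p}$. The type of $\MM$ supplies the matching lower bound.

\begin{proof}[Proof of Theorem \ref{thm:bmw}]
By Theorem \ref{thm:main}, $\MM$ contains $\f$-cubes for some $p$-profile $\f$. Restricting to a $k$-dimensional face of $\HH_N^\f$, where $N\geq k$, shows that
\begin{equation} \label{eq:face}
\cc_\MM\big(\{-1,1\}^k,\|\cdot\|_p\big)\leq\max_{1\leq j\leq k}\frac{\f(j/N)}{(j/N)^{1/p}}\cdot\max_{1\leq j\leq k}\frac{(j/N)^{1/p}}{\f(j/N)}\leq\max_{1\leq j\leq k}\frac{(j/N)^{1/p}}{\f(j/N)}.
\end{equation}
To prove \eqref{eq:attained}, we may assume that $\BMW_p(\MM)<\infty$. Take $N=k!$. Each $j/N$ in \eqref{eq:face} is then of the form $1/n$ with $n\in\N$, and \eqref{eq:test} gives $1=\f(1)\leq\BMW_p(\MM)n^{1/p}\f(1/n)$. This proves \eqref{eq:attained}.

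In general, fix $s\in[1,p)$, so that $T=\BMW_s(\MM)<\infty$, and take $N=4k$. For $t=j/N$ with $1\leq j\leq k$, let $n=\lfloor1/t\rfloor$. Since $1-nt\leq t\leq\frac14$ and $p<2$, \eqref{eq:profile-bounds} and \eqref{eq:test} give
\begin{equation*}
\frac12\leq1-t^{1/p}\leq\f(nt)\leq Tt^{-1/s}\f(t).
\end{equation*}
Substituting this into \eqref{eq:face}, we get
\begin{equation}
\cc_\MM\big(\{-1,1\}^k,\|\cdot\|_p\big)\leq2\,\BMW_s(\MM)\,(4k)^{\frac1s-\frac1p}.
\end{equation}
As $s$ can be arbitrarily close to $p$, the distortion is $k^{o(1)}$.
\end{proof}


\section{Proof of Theorem \ref{thm:examples}} \label{sec:examples}

The examples are transforms of the infinite Hamming cube. Given a measurable function $\sigma:[0,\infty)\to[0,1]$, set $\Phi(0)=0$ and
\begin{equation}
\forall\ t\geq1,\qquad\log_2\Phi(t)\eqdef\int_0^{\log_2t}\sigma(u)\diff u.
\end{equation}
On $[1,\infty)$, the function $\Phi$ is nondecreasing and $\Phi(t)/t$ is nonincreasing, so $\Phi$ is subadditive. Hence $\Phi(|A\triangle B|)$ is a metric on the collection of finite subsets of $\N$. We denote this metric space by $\MM_\sigma$. Its type is governed by the growth of $\Phi$ over long ranges of scales, whereas intervals on which $\Phi$ is constant obstruct the embedding of $\ell_q$-cubes.

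\begin{lemma} \label{lem:type}
Let $s\in[1,2]$. If $\Phi(\theta t)\leq C\theta^{1/s}\Phi(t)$ for all $\theta,t\geq1$, then $\BMW_s(\MM_\sigma)\leq C$. In the other direction, $\Phi(n)\leq\BMW_s(\MM_\sigma)n^{1/s}$ for every $n\in\N$.
\end{lemma}

\begin{proof}
Let $A_0,\ldots,A_n$ be finite sets, $t_i=|A_{i-1}\triangle A_i|$ and $t=t_1+\cdots+t_n$. If $t>0$, the assumption gives $\frac{t_i}{t}\Phi(t)^s\leq C^s\Phi(t_i)^s$ for every $i$. Summing over $i$, we get
\begin{equation*}
\Phi(|A_0\triangle A_n|)\leq\Phi(t)\leq C\Big(\sum_{i=1}^n\Phi(t_i)^s\Big)^{1/s}\leq Cn^{\frac1s-\frac12}\Big(\sum_{i=1}^n\Phi(t_i)^2\Big)^{1/2},
\end{equation*}
which also holds if $t=0$. Taking $A_i=f(x^{\{1,\ldots,i\}})$, squaring and averaging over $x$ proves \eqref{eq:bmw} with $T=C$. The second assertion is \eqref{eq:bmw} for $f(x)=\{i:\ x(i)=1\}$.
\end{proof}

\begin{lemma} \label{lem:plateau}
Let $\Lambda\geq2$ be an integer and let $R\geq1$. Suppose that for every $b\geq1$ there is $a\in[b,Rb]$ with $\Phi(\Lambda a)=\Phi(a)$. Then, for every $q\in[1,\infty)$, $J\in\N$ and $k\geq\Lambda^2(RJ)^q$, we have
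\begin{equation}
\cc_{\MM_\sigma}\big(\{-1,1\}^k,\|\cdot\|_q\big)^q\geq\frac{\Lambda J}{J+1}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $f:\{-1,1\}^k\to\MM_\sigma$ satisfies $\lambda\rho(x,y)^{1/q}\leq\Phi(|f(x)\triangle f(y)|)\leq D\lambda\rho(x,y)^{1/q}$ for all $x,y$. We may assume that $D^q<\Lambda$. For $j\in\{1,\ldots,k\}$, let
\begin{equation*}
w(j)\eqdef\max\big\{|f(x)\triangle f(y)|:\ \rho(x,y)\leq j\big\}.
\end{equation*}
The function $w$ is subadditive, because $\rho$ is a graph metric, and the monotonicity of $\Phi$ gives
\begin{equation} \label{eq:w}
\lambda j^{1/q}\leq\Phi(w(j))\leq D\lambda j^{1/q}.
\end{equation}
Choose $a\in[Jw(1),RJw(1)]$ with $\Phi(\Lambda a)=\Phi(a)$, and let $j\leq k$ be the largest index with $w(j)\leq a$. Subadditivity implies that $j\geq J$. Since $\Phi(t)/t$ is nonincreasing, we also have
\begin{equation*}
\lambda j^{1/q}\leq\Phi(a)\leq RJ\,\Phi(w(1))\leq RJD\lambda.
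\end{equation*}
Thus $j<\Lambda(RJ)^q$, and so $j+1\leq\Lambda j\leq k$. Now $w(\Lambda j)\leq\Lambda a$ and $w(j+1)>a$. By \eqref{eq:w},
\begin{equation*}
\lambda(\Lambda j)^{1/q}\leq\Phi(\Lambda a)=\Phi(a)\leq\Phi(w(j+1))\leq D\lambda(j+1)^{1/q}.
\end{equation*}
Therefore $D^q\geq\Lambda j/(j+1)\geq\Lambda J/(J+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
We start with (a). Fix positive rational numbers $\delta_m$ with $\sum_{m\geq1}\delta_m\leq1-\frac1p<\frac12$. Since $\kappa_k=k^{o(1)}$, we can choose positive integers $P_1<P_2<\cdots$, each dividing the next, such that $L_m=\delta_mP_m$ is an integer and $k_m=2^{(m+2)P_m}$ satisfies
\begin{equation} \label{eq:choice}
2^{L_m/m}=k_m^{\frac{\delta_m}{m(m+2)}}\geq m\,\kappa_{k_m}.
\end{equation}
Consider the sets
\begin{equation*}
E_m=\bigcup_{i=1}^\infty\big[iP_m-L_m,\,iP_m\big)\qquad\mbox{and}\qquad E=\bigcup_{m=1}^\infty E_m.
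\end{equation*}
The set $E_1\cup\cdots\cup E_m$ is $P_m$-periodic in $[0,\infty)$. Its density $\nu_m$ is nondecreasing in $m$ and converges to some $\nu\leq1-\frac1p$. Let $\beta=\frac{1}{p(1-\nu)}\leq1$, let $\sigma=\beta{\bf 1}_{[0,\infty)\setminus E}$ and set $\MM=\MM_\sigma$.

We check that $p_\MM=p$. Define $s_m\in[1,p]$ by $1/s_m=\beta(1-\nu_m)$, so that $s_m\to p$. Every interval $I\subseteq[0,\infty)$ satisfies $|I\setminus E|\leq(1-\nu_m)|I|+P_m$. Hence $\Phi(\theta t)\leq2^{P_m}\theta^{1/s_m}\Phi(t)$ for all $\theta,t\geq1$, and Lemma \ref{lem:type} gives $p_\MM\geq p$. If $l>m$, then $P_l-L_l\geq P_l/2\geq P_m$, so $E_l$ does not meet $[0,P_m)$. Consequently,
\begin{equation*}
\log_2\Phi(2^{P_m})=\beta(1-\nu_m)P_m\geq P_m/p
\end{equation*}
for every $m$, and the second assertion of Lemma \ref{lem:type} gives $p_\MM\leq p$.

Since $\sigma$ vanishes on $E_m$, Lemma \ref{lem:plateau} applies with $\Lambda=2^{L_m}$, $R=2^{P_m}$ and $J=1$. If $m\geq q$, then $k_m\geq\Lambda^2R^q$, and so
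\begin{equation*}
\cc_\MM\big(\{-1,1\}^{k_m},\|\cdot\|_q\big)\geq2^{(L_m-1)/q}\geq\frac12\cdot2^{L_m/m}\stackrel{\eqref{eq:choice}}{\geq}\frac m2\,\kappa_{k_m}.
\end{equation*}
This proves (a).

For (b), let $L=\log_2\Lambda$ and $P=L/(1-\frac1p)$. Let $\sigma$ be the $P$-periodic function which equals $0$ on $[0,L)$ and $1$ on $[L,P)$, and set $\MM=\MM_\sigma$. The mean of $\sigma$ is $\frac1p$, and $\int_0^u(\sigma-\frac1p)$ lies in $[-\frac Lp,0]$ for every $u\geq0$. In other words,
\begin{equation*}
\forall\ t\geq1,\qquad\Lambda^{-1/p}t^{1/p}\leq\Phi(t)\leq t^{1/p}.
\end{equation*}
By Lemma \ref{lem:type}, $p_\MM=p$ and $\BMW_p(\MM)\leq\Lambda^{1/p}$. Lemma \ref{lem:plateau} with $R=2^P$, $q=p$ and $J\to\infty$ shows that $\sup_k\cc_\MM(\{-1,1\}^k,\|\cdot\|_p)\geq\Lambda^{1/p}$. In view of \eqref{eq:attained}, both inequalities are equalities.
\end{proof}

In a product one can superpose different scales, which removes the obstruction of Lemma \ref{lem:plateau}. The next proof uses the usual integral representation of snowflakes.

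\begin{proof}[Proof of Proposition \ref{prop:products}]
Let $p=p_\MM$. By Theorem \ref{thm:main}, $\MM$ contains $\f$-cubes for a $p$-profile $\f$. Fix $u>0$, and let $S\subseteq\{1,\ldots,k\}$ contain each index independently with probability $\frac12(1-e^{-u})$. The Walsh function $w_S(x)=\prod_{i\in S}x(i)$ satisfies
\begin{equation*}
\forall\ x,y\in\{-1,1\}^k,\qquad\mathbb{P}\{w_S(x)\neq w_S(y)\}=\tfrac12\big(1-e^{-u\rho(x,y)}\big).
\end{equation*}
Approximate the law of $S$ by the uniform distribution on a finite list $S^1,\ldots,S^m$, and compose $x\mapsto(w_{S^j}(x))_{j=1}^m$ with an almost isometric embedding of $\HH_m^\f$. This shows that $\{-1,1\}^k$ with the distance $\f(\frac12(1-e^{-u\rho}))$ embeds into $\MM$ with distortion arbitrarily close to $1$. By a change of variables,
\begin{equation*}
\forall\ j\in\{1,\ldots,k\},\qquad\int_0^\infty\f\Big(\frac{1-e^{-uj}}{2}\Big)^2\frac{\diff u}{u^{1+2/q}}=Cj^{2/q},
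\end{equation*}
where $C\in(0,\infty)$ because of \eqref{eq:profile-bounds} and $q>p$. Approximate these $k$ integrals by a common finite Riemann sum with nodes $u_l$ and weights $\gamma_l>0$. For each $l$, take an embedding as above with $u=u_l$, and let $\lambda_l$ be its scaling factor. Use it as a coordinate $n_l$ times, where the integers $n_l$ are chosen so that $(n_l\lambda_l^2)_l$ is nearly proportional to $(\gamma_l)_l$. The resulting map into $\ell_2^N(\MM)$, with $N=\sum_ln_l$, embeds $(\{-1,1\}^k,\rho^{1/q})$ with distortion as close to $1$ as desired.
\end{proof}


\section{Proof of Theorem \ref{thm:large}} \label{sec:large}

For $r>2$, hypothesis \eqref{eq:hyp} is no longer automatic. We shall derive it from the absence of H\"older paths. The first step is in the spirit of Laakso's characterization of snowflakes, which appears in \cite{TW05}.

\begin{lemma} \label{lem:chain}
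Let $p\geq2$ and suppose that $\MM$ does not contain $\frac2p$-H\"older paths. Then there exist $s\in(\frac p2,p]$, $C<\infty$ and a metric $\delta$ on $\MM$ such that $\delta\leq d_\MM^s\leq C\delta$.
\end{lemma}

\begin{proof}
Fix $k$ and $\e$ for which \eqref{eq:path} with $\alpha=\frac2p$ has no solution with $a_0\neq a_k$. Choose first $s\in(\frac p2,p]$ and then $C>0$ so that
\begin{equation} \label{eq:sC}
k^{\frac2p-\frac1s}\big(1+(k/C)^{1/s}\big)\leq1+\e.
\end{equation}
It suffices to show that every finite chain $b_0,\ldots,b_n\in\MM$ satisfies
\begin{equation} \label{eq:chain}
d_\MM(b_0,b_n)^s\leq C\sum_{i=1}^nd_\MM(b_{i-1},b_i)^s.
\end{equation}
Indeed, we can then let $\delta(a,b)$ be the infimum of the sum in \eqref{eq:chain} over all chains from $a$ to $b$.

Suppose that some chain violates \eqref{eq:chain}. There are finitely many nonconstant chains which use only its points and have at most as many steps. Among them, let $b_0,\ldots,b_n$ maximize the ratio $K$ of $d_\MM(b_0,b_n)^s$ to the sum in \eqref{eq:chain}, so that $K>C$. After rescaling the metric, the partial sums $\tau_i=\sum_{l\leq i}d_\MM(b_{l-1},b_l)^s$ satisfy $\tau_n=1$. Then $d_\MM(b_0,b_n)=K^{1/s}$, every step has length at most $1$, and by maximality $d_\MM(b_i,b_l)\leq(K|\tau_i-\tau_l|)^{1/s}$ for all $i,l$.

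Let $i_0=0$ and $i_k=n$, and for $0<j<k$ let $i_j$ be the least index with $\tau_{i_j}\geq j/k$. Put $a_j=b_{i_j}$. If $j<l$ and $i_j\neq i_l$, then $j/k\leq\tau_{i_j}\leq\tau_{i_l-1}\leq l/k$. Hence, for all $j<l$,
\begin{equation*}
d_\MM(a_j,a_l)\leq\Big(\frac{K(l-j)}{k}\Big)^{1/s}+1\leq\big(1+(k/K)^{1/s}\big)\Big(\frac{l-j}{k}\Big)^{1/s}d_\MM(a_0,a_k).
\end{equation*}
By \eqref{eq:sC}, the points $a_0,\ldots,a_k$ satisfy \eqref{eq:path} with $\alpha=\frac2p$, which is a contradiction.
\end{proof}

\begin{lemma} \label{lem:snowconc}
Let $s\geq1$ and suppose that a metric $\delta$ on $\MM$ satisfies $\delta\leq d_\MM^s\leq C\delta$. Then, for every $r\in[s,2s]$, the space $(\MM,d_\MM)$ satisfies \eqref{eq:hyp} with $q=r$ and $A=8(3\pi C)^{1/s}$.
\end{lemma}

\begin{proof}
Let $\mu$ be a median of $Z=Z_t^f$, and define
\begin{equation*}
F(a,b)=\inf\big\{\delta(a,a')+\delta(b,b'):\ a',b'\in\MM,\ d_\MM(a',b')\leq\mu\big\}\qquad\mbox{and}\qquad W=F\big(f(x),f(x^{S_t})\big).
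\end{equation*}
We apply Lemma \ref{lem:conc} in the metric space $(\MM,\delta)$ with the exponent $r/s\in[1,2]$. Using $\delta\leq d_\MM^s$ and $\|\cdot\|_2\leq\|\cdot\|_{r/s}$, we get
\begin{equation*}
\|W-\E W\|_{L_{r/s}}\leq\pi\Big(\E\sum_{i=1}^n\dd_if(x)^r\Big)^{s/r}=\pi\mathcal{N}(f)^s.
\end{equation*}
Since $W$ vanishes with probability at least $\frac12$, we have $\E W\leq2\E|W-\E W|$, and thus $\|W\|_{L_{r/s}}\leq3\pi\mathcal{N}(f)^s$. The triangle inequality for $d_\MM$ and the bound $d_\MM\leq(C\delta)^{1/s}$ give $(Z-\mu)_+\leq2(CW)^{1/s}$. Therefore,
\begin{equation*}
\|(Z-\mu)_+\|_{L_r}\leq2(3\pi C)^{1/s}\mathcal{N}(f).
\end{equation*}
Using the constraint $d_\MM(a',b')\geq\mu$ in the definition of $F$ gives the same bound for $(\mu-Z)_+$. The conclusion follows from $\|Z-\E Z\|_{L_r}\leq2\|Z-\mu\|_{L_r}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Suppose that $\MM$ contains neither obstruction, and let $s$ be given by Lemma \ref{lem:chain}. By Lemma \ref{lem:compact}, there are $r\in(p,2s]$, $k\in\N$ and $\e\in(0,1]$ such that $\cc_\MM(\HH_k^\f)>1+\e$ for every $r$-profile $\f$. As $s\leq p<r$, Lemma \ref{lem:snowconc} allows us to apply Proposition \ref{prop:extract} with $q=r$. Inequality \eqref{eq:extract} then says that $\MM$ has Enflo type $r$.

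Conversely, suppose that $\MM$ has Enflo type $r>p$ with constant $T$. By \eqref{eq:test} with $t=\frac1n$, it does not contain $\f$-cubes for any $p$-profile $\f$. Assume that $a_0,\ldots,a_k$ satisfy \eqref{eq:path} with $a_0\neq a_k$, $\alpha=\frac2p$ and $\e=1$. Let $n=k^2$ and define $f(x)=a_{j(x)}$, where $j(x)$ is the point of $\{0,\ldots,k\}$ nearest to $\sum_{i=1}^nx(i)$. Flipping a coordinate changes $j(x)$ by at most $2$. If $\sum_ix(i)\geq k$, then $f(x)=a_k$ and $f(-x)=a_0$. Hence \eqref{eq:enflo} gives
\begin{equation*}
\mathbb{P}\Big\{\sum_{i=1}^{k^2}x(i)\geq k\Big\}\leq(2T)^rk^2\Big(\frac2k\Big)^{2r/p}.
\end{equation*}
As $k\to\infty$, the left-hand side has a positive limit by the central limit theorem, while the right-hand side tends to $0$. Thus $\MM$ does not contain $\frac2p$-H\"older paths.
\end{proof}


\section{Discussion and open problems} \label{sec:disc}

\noindent {\bf 1.} Type enters the proofs of Theorems \ref{thm:main} and \ref{thm:bmw} only through the test functions of Lemma \ref{lem:test}. Hence $p_\MM$ is also the supremum of those $p\in[1,2]$ for which the much weaker inequality
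\begin{equation} \label{eq:minmax}
\min_xd_\MM\big(f(x),f(-x)\big)\leq Tn^{1/p}\max_{x,i}\dd_if(x)
\end{equation}
holds with a constant independent of $n$ and $f$, and \eqref{eq:attained} remains valid with the constant of \eqref{eq:minmax}. In the other direction, the proof of \eqref{eq:mixed} shows that for $1\leq q\leq r<p_\MM$ the $L_q$ norm of the diagonals is controlled by the $L_q(\ell_r)$ norm of $\nabla f$. It would be interesting to know whether Enflo type $r$ implies this estimate for $q=1$ at the endpoint $r=p_\MM$.

\medskip

\noindent {\bf 2.} Theorem \ref{thm:dichotomy} includes the exponent $r=2$. Together with the compactness argument of Lemma \ref{lem:compact}, it shows that a metric space without Enflo type $2$ contains $\f$-cubes for some $2$-profile $\f$. This has a topological consequence. Finite subsets of $[0,1]^\N$ with the metric $\delta(a,b)=\sum_{j\geq1}2^{-j}|a_j-b_j|$ can be approximated by subsets of $(\{-1,1\}^k,\rho/k)$. Therefore some ultralimit of pointed rescalings of $\MM$ contains $([0,1]^\N,\f\circ\delta)$ isometrically, and by \eqref{eq:profile-bounds} this is a homeomorphic copy of the Hilbert cube. In particular, if all such ultralimits have finite topological dimension, then $\MM$ has Enflo type $2$.

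\medskip

\noindent {\bf 3.} The dimension $k$ in Theorem \ref{thm:quant} is logarithmic in the metric stable type constant. In the linear theorem of \cite{Pis83}, the dimension is at least a power of the stable type constant. Our loss comes from summing a first moment bound over all pairs of vertices of the $k$-dimensional cube. We do not know whether a polynomial bound holds for general metric spaces.

\medskip

\noindent {\bf 4.} For infinite-dimensional normed spaces, the Maurey--Pisier theorem allows one to take $\f(t)=t^{1/p}$ with $p=p_\MM$. The spaces of Section \ref{sec:examples} avoid this because their geometry changes with the scale. Which geometric assumptions on $\MM$ restore the power profile? A natural case to consider is that of spaces with a convex geodesic bicombing.

\end{document}
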